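\documentclass[10pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\la{\langle}
\def\ra{\rangle}
\def\s{\sigma}
\def\he{\hat e}
\def\dist{\mathrm{dist}}

\title{Yang--Mills connections on every bundle over a simply connected four-manifold with torus symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Yang--Mills equation
$$d_A^*F_A=0$$
on a prescribed principal bundle over a closed simply connected Riemannian four-manifold $M$. Assuming only that a two-torus acts effectively on $M$ by isometries, we prove that it has a solution on every bundle with compact structure group. If $b_2(M)>0$, every $SO(3)$-bundle and every $SU(2)$-bundle carries irreducible solutions of arbitrarily large energy. This applies to $\mathbb{CP}^2$, to $S^2\times S^2$ and to all toric K\"ahler surfaces, and it includes bundles on which the energy has no minimizer.
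\end{abstract}

\section{Introduction}

We investigate the existence of solutions to the Yang--Mills equation
\begin{equation}\label{eq:YM}
d_A^*F_A=0
\end{equation}
on a given principal bundle, with compact structure group, over a closed oriented Riemannian four-manifold $M$. Here $A$ is a smooth connection and $F_A=F_A^++F_A^-$ is its curvature, split into self-dual and anti-self-dual parts. The solutions are the critical points of the energy $\frac12\int_M|F_A|^2$. Those with $F_A^+=0$ or $F_A^-=0$ are called instantons, and they minimize the energy.

For an abelian group, Hodge theory provides a solution on every bundle. It is a basic open question whether the same is true for a non-abelian group. The difficulty is that the energy is conformally invariant in dimension four, so it may concentrate at points, and the bundle may change in the limit.

Sedlacek \cite{se} showed that direct minimization yields a solution on a possibly different bundle. For $SU(2)$ this may be the trivial connection. Taubes \cite{t1,t3} obtained instantons on all $SU(2)$-bundles whose Chern number $c_2$ has the appropriate sign when the intersection form is definite, and on those with $|c_2|$ large in general.

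Solutions that are not instantons were found on the round sphere $S^4$ by Sibner, Sibner and Uhlenbeck \cite{ssu} and by Sadun and Segert \cite{ss}. Further families are due to Bor \cite{bo} on $S^4$ and $\mathbb{CP}^2$, to Parker \cite{pa} on $S^1\times S^3$ and on deformations of $S^4$, and to Wang \cite{wa} on $S^2\times S^2$ and $S^1\times S^3$. These constructions concern particular manifolds with highly symmetric metrics. Gluing an instanton to one of the opposite duality is obstructed, as shown by Yin \cite{y} and by Waldron and Yin \cite{wy}. We are not aware of an existence theorem that covers all bundles for a general class of metrics on a manifold with $b_2>0$.

Our goal is to solve \eqref{eq:YM} on \emph{every bundle} under the following assumption, which involves no condition on the curvature.

\begin{itemize}
\item[$(M)$] $M$ is a closed simply connected Riemannian four-manifold on which the torus $\T^2$ acts effectively by isometries.
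\end{itemize}

We begin with the groups of rank one.

\begin{theorem}\label{thm:main1}
Assume $(M)$ and $b_2(M)>0$. Then every $SO(3)$-bundle and every $SU(2)$-bundle over $M$ carries a sequence $(B_k)$ of irreducible Yang--Mills connections such that
$$\int_M|F_{B_k}^+|^2\to\infty\qquad\text{and}\qquad\int_M|F_{B_k}^-|^2\to\infty.$$
\end{theorem}

\begin{examples}
\begin{itemize}
\item[$(a)$] Every connected sum of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$ has an effective $\T^2$-action \emph{\cite{or}}, and any invariant metric satisfies $(M)$. This includes the toric K\"ahler surfaces and the Einstein metrics of Page and of Chen, LeBrun and Weber.
\item[$(b)$] Over a toric K\"ahler surface, the $SU(2)$-bundle with $c_2=1$ has no instanton. Indeed, an instanton would define a holomorphic bundle of rank two with Euler characteristic $1$ and with $h^2=0$. This bundle would have a nonzero holomorphic section, which is parallel by the Bochner formula, and then $c_2=0$. As the infimum of the energy is the topological lower bound, it is not attained. Over $\mathbb{CP}^2$ and $S^2\times S^2$ this bundle has no reducible connection either, because no integral class has square $-1$.
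\end{itemize}
\end{examples}

The second theorem answers the existence question for all manifolds satisfying $(M)$.

\begin{theorem}\label{thm:main2}
Assume $(M)$ and let $G$ be a compact Lie group. Then every principal $G$-bundle over $M$ carries a Yang--Mills connection. If $b_2(M)>0$ and the Lie algebra of $G$ is not abelian, it carries Yang--Mills connections of arbitrarily large energy.
\end{theorem}

We do not settle the question for metrics without symmetry.

The guiding idea comes from the work of Clapp and Culebro \cite{cc} on scalar field equations. They place disjoint building blocks, each with a continuous symmetry, in a problem that has only a finite group of symmetries. Compactness holds because the orbits of that group have more points than the blocks have units of energy.

Our blocks are two monopoles wrapped along orbits $C_+$ and $C_-$ of a circle in $\T^2$. One is self-dual and carries about $m_+$ instanton units. The other is anti-self-dual and carries about $m_-$ units. They are invariant under two different lifts of the circle action, which agree only on the cyclic group $\Z_N$ of order $N=m_++m_-$. The difference $m_+-m_-$ selects the bundle, and $N$ is free to be large. Each block then has about $N/2$ units, too few to shed a $\Z_N$-orbit of instantons. The quantitative form of this fact is the compactness criterion in Theorem \ref{thm:compactness}.

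In place of the mountain pass theorem of \cite{cc} we use a Lyapunov--Schmidt reduction. It leads to a balancing condition on the two loops; see Theorem \ref{thm:principle}. We satisfy this condition with a tightly wound double helix, held in place by a large harmonic two-form. This is where $b_2>0$ is needed.

Several other ideas are borrowed. Monopoles and antimonopoles along circle orbits were used in \cite{ssu}. The two lifts correspond to the two types of constituent monopoles of a periodic instanton, found by Kraan and van Baal \cite{kb} and by Lee and Lu \cite{ll}. Foscolo and Ross \cite{fr} glued both types into an abelian background to produce instantons on $\R^3\times S^1$. A pair of different types and opposite dualities is the ``magnetic bion'' of \"Unsal \cite{u}. The stress-energy tensor is used to derive balancing conditions in \cite{y}.

Section 2 contains the construction of approximate solutions, and Section 3 the compactness criterion. In Section 4 we reduce \eqref{eq:YM} to the balancing condition. We verify that condition and prove Theorems \ref{thm:main1} and \ref{thm:main2} in Section 5.

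\section{A family of approximate solutions}

In Sections 2--4, $M$ is closed, oriented and simply connected, and the circle $\R/2\pi\Z$ acts on it by isometries $g_s$, with generator $\xi$. The action has a fixed point $o$, as $\chi(M)>0$. Unless a group is specified, \emph{invariant} refers to this action.

We regard an $SO(3)$-bundle as an oriented Euclidean vector bundle $E$ of rank three, and we identify $\mathfrak{so}(E)$ with $E$ by the cross product. For $E$-valued one-forms set $(a\times b)_{ij}:=a_i\times b_j-a_j\times b_i$. With $|F|^2:=\sum_{i<j}|F_{ij}|^2$ we have
$$F_{A+a}=F_A+d_Aa+\tfrac12a\times a\qquad\text{and}\qquad p_1(E)=\frac1{4\pi^2}\int_M\la F_A\wedge F_A\ra.$$
These bundles are classified by $w_2$ and $p_1$, and $w_2$ determines $p_1$ modulo $4$; see \cite{dw}. We write $|\cdot|_q$ for the $L^q$-norm.

\subsection{The abelian field}

Let $\cP\subset\R^5$ be a compact convex set with nonempty interior. Let $x_+$ and $x_-$ be points of $M$ that depend smoothly on $p\in\cP$ and whose orbits $C_+$ and $C_-$ are free and distinct. Set $M^\circ:=M\smallsetminus(C_+\cup C_-)$. The letter $\s$ stands for a sign. All estimates and limits in Sections 2--4 are uniform in $p$.

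Let $\lambda_\s:=|\xi(x_\s)|$, and choose linear isometries $I_\s:\R^3\to\xi(x_\s)^\perp$ depending smoothly on $p$. For small $\delta>0$, the maps
$$(v,s)\mapsto g_s\exp_{x_\s}(\lambda_\s I_\s v),\qquad r:=|v|<\delta,\quad s\in\R/2\pi\Z,$$
parametrize tubes $U_\s$ with disjoint closures. In these coordinates $\xi=\partial_s$ and the metric is $\lambda_\s^2(|dv|^2+ds^2)+O(r)$. We choose $I_\s$ so that $ds\wedge dv_1\wedge dv_2\wedge dv_3$ is positive on $U_+$ and negative on $U_-$. We put $r:=\delta$ outside the tubes, and $M_\s:=M\smallsetminus U_{-\s}$.

As $b_1(M)=0$, the Hodge Laplacian on one-forms has an inverse $\mathsf G$. By Hadamard's parametrix construction (see \cite[Section 17.4]{ho}), its kernel has the form
\begin{equation}\label{eq:green}
\mathsf G(z,z')=\frac{\Pi(z,z')}{4\pi^2D(z,z')}+\mathsf R(z,z'),\qquad|\nabla^j\mathsf R|\leq C_j\,\dist(z,z')^{-j-1/2}.
\end{equation}
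Here $\Pi$ and $D$ are smooth, and $D$ is symmetric and positive off the diagonal. Near the diagonal, $\Pi$ is parallel transport and $D=\dist^2$.

Let $[C_\s]$ be the current of integration over $C_\s$, oriented by $\xi$. Given harmonic two-forms $\kappa=\kappa^++\kappa^-$ that depend smoothly on $p$, define
\begin{equation}\label{eq:f}
\alpha_\s:=-4\pi\,\mathsf G[C_\s],\qquad f_\s:=\s\,d\alpha_\s+*d\alpha_\s+\kappa^\s,\qquad f:=f_++f_-.
\end{equation}
These forms are invariant, and $*f_\s=\s f_\s$. Since $C_\s$ is a closed curve, $d^*\alpha_\s=0$. Therefore
\begin{equation}\label{eq:source}
d^*f_\s=-4\pi\s[C_\s],
\end{equation}
and $f_\s$ is smooth, closed and coclosed away from $C_\s$.

Let $\varpi$ be the pullback of the area form of $S^2$ under $\he:=v/r$, and set $f_0:=r^{-2}dr\wedge ds-\varpi$.

\begin{lemma}\label{lem:dirac}
On $U_\s\smallsetminus C_\s$ one has $|\nabla^j(\s f-f_0)|\leq C_jr^{-1-j}$ for every $j\geq0$.
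\end{lemma}

\begin{proof}
By invariance it suffices to consider $z=(v,0)$. For $z'=(0,s')$ we have
$$D(z,z')=\lambda_\s^2(r^2+s'^2)+O((r+|s'|)^3),\qquad\Pi(z,z')\xi^\flat=\lambda_\s^2\,ds+O(r+|s'|),$$
with smooth remainders. As $\int_\R(r^2+s'^2)^{-1}ds'=\pi/r$, formula \eqref{eq:green} shows that the derivatives of order $j\geq1$ of $\alpha_\s+ds/r$ are $O(r^{-j})$. Let $*_0$ be the flat Hodge star for the orientation $ds\wedge dv_1\wedge dv_2\wedge dv_3$. Then $\s*=*_0+O(r)$ and $f_0=(1+*_0)\,d(-ds/r)$. Since $\s f-(1+\s*)d\alpha_\s$ is smooth on $U_\s$, the claim follows.
\end{proof}

In particular, the flux of $\s f$ through a small sphere linking $C_\s$ is $-4\pi$. Because the loops have codimension three, $M^\circ$ is simply connected and $H^2(M;\Z_2)$ injects into $H^2(M^\circ;\Z_2)$.

\begin{definition}
The family $(x_+,x_-,\kappa)$ is \emph{admissible for} $w\in H^2(M;\Z_2)$ if, for every $p\in\cP$, the class of $f/2\pi$ on $M^\circ$ is integral and its reduction modulo $2$ is the restriction of $w$.
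\end{definition}

We fix an admissible family. There is a Hermitian line bundle $L$ over $M^\circ$ with a connection of curvature $if$, and it is unique up to isomorphism. Define the invariant function $\phi$ on $M^\circ$ by $d\phi=-i_\xi f$ and $\phi(o)=0$. The operator $\nabla_\xi-i\phi$ generates a flow on $L$ that preserves the connection. At time $2\pi$ this flow is a parallel automorphism which is the identity over $o$, so it is the identity. Hence, for every $m\in\Z$, the operator $\nabla_\xi-i(\phi+m)$ generates a circle action on $L$ preserving the connection.

Let $\beta$ be the part of $\s f-f_0$ that does not contain $ds$. The invariant one-form
$$\gamma_\s:=\int_0^1t\,i_v\beta(tv)\,dt+\Big(\s\phi+\frac1r\Big)ds$$
on $U_\s\smallsetminus C_\s$ satisfies, by Lemma \ref{lem:dirac},
\begin{equation}\label{eq:gamma}
d\gamma_\s=\s f-f_0,\qquad|d\gamma_\s|\leq C/r,\qquad|\gamma_\s|\leq C(1+|\log r|).
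\end{equation}

\subsection{Inserting the monopoles}

Given functions $W$ and $h$ of $r$, consider the connection $-(1-W)\,\he\times d\he+h\,\he\,ds$ on the trivial bundle with fibre $\R^3$. It satisfies $\nabla\he=W\,d\he$, and its curvature is
\begin{equation}\label{eq:curvature}
W'dr\wedge(\he\times d\he)-(1-W^2)\,\varpi\,\he+(h'\,dr\,\he+hW\,d\he)\wedge ds.
\end{equation}
The Prasad--Sommerfield monopole $A_\infty$ corresponds to
$$W(r):=\frac r{\sinh r},\qquad h(r):=\coth r-\frac1r;$$
see \cite{ah}. It is smooth on $\R^3\times\R$, and its curvature $F_\infty$ is self-dual for $*_0$. Let $A^m$ be the connection given by $W(mr)$ and $mh(mr)$, altered on $r\geq\delta/4$ with a fixed cut-off so that these functions become $0$ and $m-1/r$ on $r\geq\delta/2$. The alteration is exponentially small in $m$.

We fix the integer $m_+-m_-$ and let $m_\pm\to\infty$. Set
$$N:=m_++m_-\qquad\text{and}\qquad\mu:=N/2.$$
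Constants are independent of $N$. Let $\chi$ be a fixed smooth function of $\mu r$ that vanishes for $\mu r\leq1$ and equals $1$ for $\mu r\geq2$. On $U_\s$ define
$$A:=A^{m_\s}+\chi\,\gamma_\s\,\he\qquad\text{and}\qquad e:=\s\he.$$
For $\delta/2<r<\delta$ the section $e$ is parallel, $F_A=fe$, and $A(\partial_s)=(\phi+\s m_\s)e$. So the line bundle $e^\perp$, with complex structure $e\times$, has the same curvature as $L$ and the same holonomy along the orbits. The two are therefore isomorphic there as bundles with connection.

We use these isomorphisms to glue the trivial bundles over the tubes to $\R e\oplus L$. This yields an $SO(3)$-bundle $E$ over $M$, with a connection $A$ and a unit section $e$ over $M^\circ$.

Next we describe the symmetries. Define smooth sections $\Psi_\pm$ of $E$ by
$$\Psi_\s:=A(\partial_s)\ \text{ on }U_\s,\qquad\Psi_\s:=(\phi+\s m_\s)e\ \text{ outside the tubes},\qquad\Psi_+-\Psi_-=N\chi e\ \text{ on }M.$$
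Then $\cL_\s:=\nabla_\xi-\Psi_\s\times$ is a lift of $\xi$ to $E$. Over $M_\s$ it generates a circle action that preserves $A$ and $e$. Outside the tubes the two generators differ by $Ne\times$, so the two actions agree on $\Z_N$. Thus $\Z_N$ acts on all of $E$ and preserves $A$, $e$ and $\Psi_\pm$.

We also write $\cL_\s$ for the Lie derivative of forms and of connections along this lift. For $B=A+a$,
\begin{equation}\label{eq:lie}
\cL_\s B=\cL_\s A+\cL_\s a=i_\xi F_B+d_B(\Psi_\s+a(\xi)).
\end{equation}
In particular, $\cL_{-\s}A$ equals $-N\,d_A(\chi\he)$ on $U_\s$ and vanishes elsewhere.

Since $\cP$ is contractible, the bundle $L$ and the gluing maps can be chosen smoothly in $p$. For each $N$ we may then identify the $\Z_N$-bundles $E$ with a single one, on which $A$ depends continuously on $p$.

\begin{lemma}\label{lem:topology}
One has $w_2(E)=w$ and $p_1(E)=4(m_+-m_-)+k_0$, where $k_0$ is independent of $m_\pm$. Hence every $SO(3)$-bundle with $w_2=w$ is obtained for a suitable value of $m_+-m_-$.
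\end{lemma}

\begin{proof}
The bundle $E$ is $\R\oplus L$ outside the tubes, which gives $w_2(E)$. There, $\la F_A\wedge F_A\ra=f\wedge f$ is independent of $m_\pm$. On $U_\s$ let $F'$ be the part of $F_A$ without $ds$. Then $\la F_A\wedge F_A\ra=2\,d\la F',\Psi_\s\ra\wedge ds$, so
$$\int_{U_\s}\la F_A\wedge F_A\ra=-4\pi\s\int_{\{r=\delta,\,s=0\}}(m_\s+\s\phi)\,\s f=16\pi^2\s m_\s+\text{const}.$$
The last statement follows from the classification of $SO(3)$-bundles.
\end{proof}

Let $\cH$ be the space of $\Z_N$-invariant $E$-valued one-forms of class $W^{1,2}$, with norm $\|a\|^2:=|\nabla_Aa|_2^2+|a|_2^2$. The inequalities of Kato, Sobolev and Hardy (in codimension three) give
\begin{equation}\label{eq:hardy}
|a|_4+|a/r|_2\leq C\|a\|.
\end{equation}
By \emph{rescaling} we mean passing to the coordinates $(\mu v,\mu s)$ on $U_\s/\Z_N$. The rescaled tubes exhaust
$$Z:=\R^3\times(\R/\pi\Z),$$
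and the metric, multiplied by $(\mu/\lambda_\s)^2$, converges smoothly on compact sets to the flat one.

\begin{lemma}\label{lem:approx}
The following hold as $N\to\infty$.
\begin{itemize}
\item[$(a)$] After rescaling, $A\to A_\infty$ and $F_A\to F_\infty$ uniformly on compact subsets of $Z$.
\item[$(b)$] $|F_A|\leq Cr^{-2}$ and $|\nabla_Ae|\leq Cr^{-1}\exp(-Nr/4)$. In particular, $|\nabla_Ae|_2\to0$.
\item[$(c)$] $F_A^{-\s}-f_{-\s}e\to0$ and $r(F_A-fe)\to0$ in $L^2(M_\s)$.
\item[$(d)$] $\big|\int_M\la F_A,d_Ab\ra\big|\leq o(1)\|b\|$ for all $b\in\cH$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound on $\nabla_Ae$ follows from $\nabla\he=W\,d\he$. On $U_\s$ we have
$$F_A-F_{A^{m_\s}}=d(\chi\gamma_\s)\,\he-\chi\gamma_\s\wedge\nabla_A\he.$$
This vanishes for $\mu r\leq1$, and by \eqref{eq:gamma} it is bounded by $C(1+|\log r|)/r$. Since $m_\s/\mu\to1$ and $|F_{A^m}|\leq Cr^{-2}$, we obtain $(a)$ and $(b)$.

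The monopole is self-dual for $*_0=\s*+O(r)$. Hence both expressions in $(c)$ are bounded by $C(1+|\log r|)/r$, which is square integrable. On $r\geq N^{-1/2}$ they tend to zero uniformly, by \eqref{eq:curvature} and \eqref{eq:gamma}. This proves $(c)$.

Using an invariant partition of unity, we may assume in $(d)$ that $b$ is supported in $M_\s$. The Bianchi identity, $(c)$ and $(b)$ give
$$\int_M\la F_A,d_Ab\ra=2\int_M\la F_A^{-\s},d_Ab\ra=2\int_M\big\la f_{-\s},d\la e,b\ra\big\ra+o(1)\|b\|.$$
By $(b)$ and \eqref{eq:hardy}, the one-form $\la e,b\ra$ belongs to $W^{1,2}(M)$. The last integral vanishes because $f_{-\s}$ is smooth and coclosed near $M_\s$.
\end{proof}

\section{A compactness criterion}

By the Weitzenb\"ock formula, the Hessian of the energy at $A$, with the usual gauge fixing term, is
\begin{align}
\cB(a,b)&:=\int_M\la d_Aa,d_Ab\ra+\la d_A^*a,d_A^*b\ra+\la F_A,a\times b\ra\nonumber\\
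&\phantom{:}=\int_M\la\nabla_Aa,\nabla_Ab\ra+\mathrm{Ric}(a,b)+2\la F_A,a\times b\ra.\label{eq:weitz}
\end{align}
We introduce four functionals for each loop. Three detect its translations, and one detects its phase.

Let $\rho_i$, $i=1,2,3$, be the product of $v_i$ with a radial cut-off function on $\R^3$. If the cut-off takes place at a large enough scale, then
\begin{equation}\label{eq:rho}
\int_Z|F_\infty|^2\,\partial_j\rho_i=c_*\delta_{ij}\qquad\text{with \ }c_*>0.
\end{equation}
Let $\rho_{\s i}:=\rho_i(\mu v)$ on $U_\s$, extended by zero. For $b\in\cH$ set
$$\Lambda_{\s i}(b):=N^{-1/2}\int_M\rho_{\s i}\la F_A,d_Ab\ra,\qquad\Lambda_{\s0}(b):=N^{1/2}\int_M\la\cL_{-\s}A,b\ra.$$
Lemma \ref{lem:approx}$(b)$ gives $|\cL_{-\s}A|\leq CN^2\exp(-Nr/4)$. By this bound, Lemma \ref{lem:approx}$(a)$ and \eqref{eq:hardy}, the resulting map $\Lambda:\cH\to\R^8$ is bounded uniformly in $N$.

The purpose of this section is to establish the next statement.

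\begin{theorem}\label{thm:compactness}
Define $\mathsf L:\cH\times\R^8\to\cH'\times\R^8$ by
$$\mathsf L(a,c):=\big(\cB(a,\cdot)+c\cdot\Lambda,\ \Lambda(a)\big).$$
Let $N\to\infty$ along a sequence, with $p\in\cP$ allowed to vary. If $(a_N,c_N)$ is bounded and $\mathsf L(a_N,c_N)\to0$, then $\|a_N\|+|c_N|\to0$. Consequently, for large $N$, $\mathsf L$ is invertible and $\|\mathsf L^{-1}\|\leq C$.
\end{theorem}

The proof rests on two lemmas. Both use that each monopole has about half as many units as $\Z_N$ has elements. We write $a^\perp$ for the component of $a$ orthogonal to $e$.

\begin{lemma}\label{lem:gap}
For large $N$ and all $a,b\in\cH$,
$$|a^\perp|_2\leq\frac CN\|a\|\qquad\text{and}\qquad\Big|\int_M\la\cL_\s a,b\ra\Big|\leq\frac CN\|a\|\,\|b\|.$$
\end{lemma}

\begin{proof}
On $\{r\leq4/\mu\}$ the first estimate follows from \eqref{eq:hardy}. On $M_\s\cap\{r\geq4/\mu\}$ the section $\Psi_\s$ is an invariant multiple of $e$, and $N/4\leq|\Psi_\s|\leq3N/4$. Since $\nabla_\xi e=0$,
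$$(\nabla_\xi a)^\perp=\cL_\s a^\perp+\Psi_\s\times a^\perp+O(|a^\perp|).$$
Along each orbit in $M_\s$, the spectrum of $\cL_\s$ on $\Z_N$-invariant forms lies in $iN\Z$. So the $L^2$-norm of the right-hand side is at least $N/4-C$ times that of $a^\perp$. This proves the first estimate. It implies that $|\cL_\pm a|_2\leq C\|a\|$.

The same spectral property gives $|\int_{M_\s}\la\cL_\s a,b\ra|\leq N^{-1}|\cL_\s a|_2|\cL_\s b|_2$. On $U_{-\s}$ the analogous bound holds for $\cL_{-\s}$, and the difference $\cL_\s-\cL_{-\s}$ contributes at most $N|a^\perp|_2|b^\perp|_2$.
\end{proof}

Let $\cD$ be the space of $\R^3$-valued one-forms $a$ on $Z$ with $\nabla_{A_\infty}a\in L^2$ and $a/r\in L^2$. Smooth forms with compact support are dense in it. As $F_\infty$ is self-dual, the quadratic form \eqref{eq:weitz} of the monopole is
\begin{equation}\label{eq:model}
\cB_\infty(a,a)=\int_Z|\nabla_{A_\infty}a|^2+2\la F_\infty,a\times a\ra=\int_Z2|d_{A_\infty}^-a|^2+|d_{A_\infty}^*a|^2,\qquad a\in\cD.
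\end{equation}
Set $\eta_j:=i_{\partial_j}F_\infty$ for $j=0,\dots,3$, where $\partial_0:=\partial_s$.

\begin{lemma}\label{lem:kernel}
The forms $\eta_0,\dots,\eta_3$ are a basis of the kernel of $\cB_\infty$ in $\cD$.
\end{lemma}

\begin{proof}
The $\eta_j$ are linearly independent and belong to $\cD\cap L^2$. They are coclosed, and $d_{A_\infty}\eta_j=\nabla_jF_\infty$ is self-dual. So they lie in the kernel.

Let $a$ be in the kernel. Write $a=a_0+a_1$, where $a_0$ is the mean of $a$ in $s$. The coefficients of $\cB_\infty$ are independent of $s$, and $\cB_\infty\geq0$, so $\cB_\infty(a_0,a_0)=\cB_\infty(a_1,a_1)=0$.

By \eqref{eq:curvature}, at each point $F_\infty=\sum_kt_k\,\omega_k\otimes e_k$. Here $(e_k)$ is orthonormal, each $\omega_k$ is the two-form of an orthogonal complex structure, and $(t_k)=(h',hW/r,hW/r)$. Therefore
$$|\la F_\infty,a_1\times a_1\ra|\leq\Big(h'+\frac{2h}r\Big)|a_1|^2=(1-h^2)|a_1|^2.$$
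The form $a_1$ has period $\pi$ and mean zero in $s$. Hence $\int|\nabla_sa_1|^2ds\geq(2-h)^2\int|a_1|^2ds$. Since
$$(2-h)^2-2(1-h^2)=3h^2-4h+2\geq\tfrac23,$$
we get $0=\cB_\infty(a_1,a_1)\geq\frac23\int_Z|a_1|^2$. Thus $a$ is independent of $s$.

By \eqref{eq:model}, $a$ solves the linearized Bogomolny equation on $\R^3$ together with the Coulomb condition. At a monopole of charge one, the square integrable solutions of this system form a space of dimension four; see \cite{t2} and \cite[Chapter 3]{ah}. It remains to check that $a\in L^2$.

The component orthogonal to $\he$ is in $L^2$ because $|\nabla_sa|=h|a^\perp|$. Let $\beta$ be $\la a,\he\ra$, cut off near $v=0$. Then $\beta\in L^6(\R^3)$. As $\nabla\he$ decays exponentially, $(d^-\beta,d^*\beta)\in L^{6/5}(\R^3)$. This first order elliptic system has constant coefficients and a fundamental solution of size $r^{-2}$. The Hardy--Littlewood--Sobolev inequality and Liouville's theorem give $\beta\in L^2$.
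\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compactness}]
We pass to subsequences when needed.

First we show that $|a_N|_2\to0$. The one-forms $\la a_N,e\ra$ are bounded in $W^{1,2}(M)$, so they converge to some $\beta$, weakly in $W^{1,2}$ and strongly in $L^2$. They are $\Z_N$-invariant, so $\beta$ is invariant. Let $\beta'$ be an invariant one-form with compact support in $M^\circ$. Testing with $\beta'e$ and using Lemma \ref{lem:approx}$(b),(c)$, we obtain
$$\int_M\la d\beta,d\beta'\ra+\la d^*\beta,d^*\beta'\ra=0.$$
The loops have zero capacity, so we may let $\beta'\to\beta$. Then $\beta$ is harmonic, and hence $\beta=0$. Lemma \ref{lem:gap} now gives $|a_N|_2\to0$.

Next we look at the loop $C_\s$. Let $\hat a_N$ be the rescaling of $N^{1/2}a_N|_{U_\s}$. By \eqref{eq:hardy} and Lemma \ref{lem:approx}$(a)$, it converges to some $\hat a\in\cD$, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Under this normalization the functionals $\Lambda_{\s j}$ converge to
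$$\Lambda_i^\infty(b)=\int_Z\rho_i\la F_\infty,d_{A_\infty}b\ra,\qquad\Lambda_0^\infty(b)=-4\lambda_\s^2\int_Z\la d_{A_\infty}(\chi\he),b\ra.$$
For the last one we use the exponential decay of its integrand. Let $c:=\lim c_N$. Testing with compactly supported forms on $Z$, we find
\begin{equation}\label{eq:limit}
\cB_\infty(\hat a,\cdot)+\sum_{j=0}^3c_{\s j}\Lambda_j^\infty=0\ \text{ on }\cD,\qquad\Lambda_j^\infty(\hat a)=0\ \text{ for all }j.
\end{equation}
By \eqref{eq:rho}, $\Lambda_i^\infty(\eta_j)=-\frac12c_*\delta_{ij}$ for $1\leq i\leq3$ and $0\leq j\leq3$. The form $\eta_0=-d_{A_\infty}(h\he)$ is coclosed and $r^2h'\to1$, so an integration by parts gives $\Lambda_0^\infty(\eta_0)\neq0$. Thus the matrix $(\Lambda_i^\infty(\eta_j))$ is invertible. Evaluating \eqref{eq:limit} at the $\eta_j$ shows that $c_{\s j}=0$ for all $j$. Then Lemma \ref{lem:kernel} and the second part of \eqref{eq:limit} show that $\hat a=0$.

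It follows that $\int_{\{r\leq R/\mu\}}|F_A||a_N|^2\to0$ for every $R>0$. On the complement we use $|a\times a|\leq C|a||a^\perp|$ and Lemma \ref{lem:gap} to get
$$\int_{\{r\geq R/\mu\}}|\la F_A,a_N\times a_N\ra|\leq C\,\frac\mu R\,|a_N/r|_2\,|a_N^\perp|_2\leq\frac CR.$$
Hence $\int_M\la F_A,a_N\times a_N\ra\to0$. Since $\cB(a_N,a_N)\to0$ and $|a_N|_2\to0$, identity \eqref{eq:weitz} gives $\|a_N\|\to0$.

This implies that $\|a\|+|c|\leq C\|\mathsf L(a,c)\|$ for large $N$. By \eqref{eq:weitz}, $\mathsf L$ is a Fredholm operator of index zero, so it is invertible.
\end{proof}

\section{An existence principle for Yang--Mills connections}

\subsection{A weighted equation}

The stress-energy tensor of a two-form $F$ is given, in an orthonormal frame, by
$$T(F)_{ij}:=\sum_k\la F_{ik},F_{jk}\ra-\tfrac12|F|^2\delta_{ij}=2\sum_k\la F^+_{ik},F^-_{jk}\ra.$$
It is symmetric and trace free. For a vector field $X$, the Bianchi identity shows that $d_B(i_XF_B)$ is the covariant Lie derivative of $F_B$. So, for every smooth connection $B$ and every smooth function $\Theta$,
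\begin{equation}\label{eq:pohozaev}
\int_M\Theta\la F_B,d_B(i_XF_B)\ra=\int_M\Theta\la T(F_B),\nabla X\ra-\frac12\int_M|F_B|^2X(\Theta).
\end{equation}
For $c\in\R^8$ set
$$\Theta_c:=1+N^{-1/2}\sum_\s\sum_{i=1}^3c_{\s i}\,\rho_{\s i}.$$

\begin{lemma}\label{lem:weighted}
For large $N$ there is a pair $(a,c)\in\cH\times\R^8$, depending continuously on $p$, such that $B:=A+a$ is smooth and
$$d_B^*(\Theta_cF_B)=0.$$
Moreover, $\|a\|+|c|\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
We look for $(a,c)$ such that $\Lambda(a)=0$ and
\begin{equation}\label{eq:auxiliary}
\int_M\Theta_c\la F_B,d_Bb\ra+\la d_A^*a,d_B^*b\ra+N^{1/2}\sum_\s c_{\s0}\la\cL_{-\s}B,b\ra=0\qquad\text{for all \ }b\in\cH.
\end{equation}
The left-hand side is a polynomial in $(a,c)$ with values in $\cH'$. Its constant term tends to zero by Lemma \ref{lem:approx}$(d)$. Its linear term is $\cB(a,\cdot)+c\cdot\Lambda$.

The terms of higher degree are uniformly bounded multilinear maps. For $N^{1/2}c_{\s0}\int\la\cL_{-\s}a,b\ra$ this follows from Lemma \ref{lem:gap}. For $\int(\Theta_c-1)\la F_A,a\times b\ra$ it follows from $|F_A|\leq Cr^{-2}$ and \eqref{eq:hardy}. The remaining terms do not contain $F_A$, and they are controlled by the $L^4$-bound in \eqref{eq:hardy}. By Theorem \ref{thm:compactness} and the contraction principle, there is a unique solution in a small ball of fixed radius. It is continuous in $p$ and tends to zero.

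By averaging over $\Z_N$, equation \eqref{eq:auxiliary} holds for all $b$ of class $W^{1,2}$. That is,
\begin{equation}\label{eq:strong}
d_B^*(\Theta_cF_B)+Y=0,\qquad Y:=d_Bd_A^*a+N^{1/2}\sum_\s c_{\s0}\,\cL_{-\s}B.
\end{equation}
This is an elliptic system for $a$ with smooth coefficients. Its critical terms have the form $a\cdot\nabla a$ and $a\cdot a\cdot a$, and regularity follows in the usual way. Namely, these terms are linear in $\nabla a$ and $a$, with coefficients in $L^4$ and $L^2$. Each coefficient is the sum of a smooth one and a small one, and the small ones can be absorbed in the $W^{2,q}$-estimate for any $q\in(1,2)$. Then a bootstrap shows that $a$ is smooth.

By \eqref{eq:lie}, $Y=t\,i_\xi F_B+d_B\zeta$ for some $t\in\R$ and some section $\zeta$. We have $\la F_B,d_Bd_B\zeta\ra=0$. Moreover, \eqref{eq:pohozaev} vanishes for $X=\xi$ and $\Theta=\Theta_c$, because $\xi$ is a Killing field and $\Theta_c$ is invariant. So the two summands in \eqref{eq:strong} are orthogonal in $L^2$, and both of them vanish.
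\end{proof}

Note that
\begin{equation}\label{eq:close}
|F_B-F_A|_2\to0.
\end{equation}

\subsection{The balancing condition}

The displacements of the two loops form the six-dimensional space
$$\cN_p:=(T_{x_+}M/\R\xi)\oplus(T_{x_-}M/\R\xi).$$
We define the \emph{force} $\cF_p:\cN_p\to\R$ by
\begin{equation}\label{eq:force}
\cF_p(X^+,X^-):=f_+(X^-,\xi)\big|_{x_-}-f_-(X^+,\xi)\big|_{x_+}.
\end{equation}
An invariant vector field $X$ determines the element $(X(x_+),X(x_-))$ of $\cN_p$. Let $\cS X$ be the symmetric trace-free part of $\nabla X$.

\begin{lemma}\label{lem:force}
Every smooth section of $\cN$ over $\cP$ is represented by a smooth family of invariant vector fields $X$ with $\cS X=0$ on $C_+\cup C_-$. For such a family, and for $B$ and $c$ as in Lemma \ref{lem:weighted},
$$\int_M|F_B|^2X(\Theta_c)\to32\pi^2\cF_p(X)\qquad\text{as \ }N\to\infty.$$
\end{lemma}

\begin{proof}
On $U_\s$ take a field that is affine in $v$ and independent of $s$, and cut it off. Its linear part lets us prescribe all entries of the symmetric part of $\nabla X$ at $v=0$, except for the $ss$-entry. So we can make that tensor a multiple of the metric. Then $|\cS X|\leq Cr$.

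By Lemma \ref{lem:weighted} and \eqref{eq:pohozaev},
$$\int_M|F_B|^2X(\Theta_c)=2\int_M\Theta_c\la T(F_B),\cS X\ra.$$
On $M_\s$ the integrand is a bilinear expression in $rF_B^\s$ and $F_B^{-\s}$ with bounded coefficients, and $\Theta_c\to1$ uniformly. By Lemma \ref{lem:approx}$(c)$ and \eqref{eq:close}, the right-hand side tends to $2\int_M\la T(f),\nabla X\ra$.

Self-dual and anti-self-dual matrices commute, and near each loop one of the forms $f_\pm$ is smooth. Hence, in the sense of distributions and with summation over repeated indices,
$$\nabla_iT(f)_{ij}=-2(f_-)_{jk}(d^*f_+)_k-2(f_+)_{jk}(d^*f_-)_k.$$
From \eqref{eq:source} we conclude that
$$\int_M\la T(f),\nabla X\ra=8\pi\oint_{C_-}i_Xf_+-8\pi\oint_{C_+}i_Xf_-=16\pi^2\cF_p(X).\qedhere$$
\end{proof}

We can now formulate the existence principle.

\begin{theorem}\label{thm:principle}
Let $(x_+,x_-,\kappa)$ be admissible for $w$. Let $X_0$ be a Killing field that commutes with $\xi$, and let $X_1,\dots,X_5$ be smooth sections of $\cN$ which, together with $X_0$, give a basis of $\cN_p$ for every $p\in\cP$. Assume that the map
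$$\cP\to\R^5,\qquad p\mapsto(\cF_p(X_1),\dots,\cF_p(X_5)),$$
has no zero on $\partial\cP$ and has nonzero Brouwer degree. Then every $SO(3)$-bundle with $w_2=w$ carries a sequence of irreducible Yang--Mills connections with $|F^+|_2\to\infty$ and $|F^-|_2\to\infty$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:topology} we may choose $m_+-m_-$ so that $E$ is the given bundle. Represent $X_1,\dots,X_5$ as in Lemma \ref{lem:force}. The degree is stable under uniform convergence. So, for large $N$, there is $p\in\cP$ such that
\begin{equation}\label{eq:system}
\int_M|F_B|^2X_j(\Theta_c)=0
\end{equation}
for $j=1,\dots,5$. By \eqref{eq:pohozaev} this also holds for the Killing field $X_0$.

We read \eqref{eq:system} as a linear system for the six numbers $c_{\s i}$ with $i\geq1$. By Lemma \ref{lem:approx}$(a)$, \eqref{eq:close} and \eqref{eq:rho},
$$\frac1{N\mu}\int_M|F_B|^2X_j(\rho_{\s i})=c_*\,dv_i(X_j(x_\s))+o(1).$$
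The leading matrix is invertible, uniformly in $p$, because the $X_j$ give a basis of $\cN_p$. Hence $\Theta_c=1$, and $B$ solves \eqref{eq:YM}.

Lemma \ref{lem:approx}$(a)$ and \eqref{eq:close} also show that the rescaling of $F_B$ on $U_\s$ tends to $F_\infty$ in $L^2_{\rm loc}(Z)$. Therefore $|F_B^\s|_2^2\geq N/C$ for both signs. The curvature of a reducible connection takes values in a line at each point, whereas the values of $F_\infty$ span $\R^3$. So $B$ is irreducible for large $N$.
\end{proof}

\section{The proof of the main results}

Assume $(M)$ and $b_2(M)>0$. We orient $M$ so that there is a self-dual harmonic two-form $\omega\neq0$. Like every harmonic form, it is $\T^2$-invariant.

By the structure theorem of Orlik and Raymond \cite{or}, $M/\T^2$ is a polygon, and the action is free over its interior. Over each edge lies an embedded two-sphere, which is fixed pointwise by a circle subgroup and is rotated by the quotient circle. These spheres generate $H_2(M;\Z)$. We fix one of them, $\Sigma$, with $\int_\Sigma\omega\neq0$.

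Let $\nu,\nu'$ be the Killing fields of an integral basis of the Lie algebra of $\T^2$, such that $\nu$ vanishes on $\Sigma$. Define $\T^2$-invariant functions $K$ (on the free part of $M$) and $\psi$ by
$$K:=\frac{|\nu|^2}{|\nu\wedge\nu'|},\qquad d\psi=\omega(\cdot,\nu),\quad\psi|_\Sigma=0.$$

\begin{lemma}\label{lem:rectangle}
After replacing $\omega$ by $-\omega$ if necessary, there are $t>0$ and a closed coordinate rectangle $Q$ in the interior of $M/\T^2$ such that $\nabla(K-t\psi)$ has no zero on $\partial Q$ and has degree $\pm1$ on $Q$.
\end{lemma}

\begin{proof}
Let $y$ parametrize a meridian of $\Sigma$, let $\ell(y):=|\nu'|$, and let $\mathbf n(y)$ be a unit normal field to $\Sigma$ along the meridian. For $y$ in a compact subinterval and small $\varrho>0$, the points $\exp(\varrho\,\mathbf n(y))$ give coordinates $(y,\varrho)$ on the space of free orbits. At these points $\nu=\varrho\tilde\nu$, where $\tilde\nu$ is smooth up to $\varrho=0$. There $(\mathbf n,\tilde\nu)$ is an orthonormal normal frame. Therefore
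$$K=\frac\varrho{\ell(y)}+O(\varrho^2),\qquad\psi=\frac12b(y)\varrho^2+O(\varrho^3),\qquad b:=\omega(\mathbf n,\tilde\nu),$$
with remainders that are smooth up to $\varrho=0$.

By self-duality, $\pm b$ is the density of $\omega|_\Sigma$. So we may assume that $b$ is positive somewhere. The function $k:=b\ell^2$ tends to zero at the poles of $\Sigma$. Hence there is an interval $[y_0,y_1]$ on which $k>0$, with $k'(y_0)>0>k'(y_1)$. Substituting $\varrho=R/(tb\ell)$, we get
$$t(K-t\psi)\to\frac{R-R^2/2}{k(y)}\qquad\text{in \ }C^1(Q),\quad Q:=[y_0,y_1]\times[\tfrac12,\tfrac32],$$
as $t\to\infty$. Each partial derivative of the limit has opposite strict signs on the two corresponding sides of $Q$. The claim follows for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Connections on an $SU(2)$-bundle correspond to connections on its adjoint $SO(3)$-bundle. So it suffices to verify the hypotheses of Theorem \ref{thm:principle} for a given $w\in H^2(M;\Z_2)$.

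\smallskip
\emph{The loops.} Fix $t$ and $Q$ as in Lemma \ref{lem:rectangle}. Over a neighborhood of $Q$ we use coordinates $(\theta_1,\theta_2,q_1,q_2)$ with $\nu=\partial_{\theta_1}$ and $\nu'=\partial_{\theta_2}$. The metric depends only on $q$. For a large even integer $n$, consider the circle subgroup generated by
$$\xi:=n\nu+\nu'=n\nu_n,\qquad\nu_n:=\nu+\nu'/n.$$
In the rest of this proof the estimates are uniform in $n$ and $p$. For $u\in\R^3=\mathrm{span}(\partial_{\theta_2},\partial_{q_1},\partial_{q_2})$ set
$$x_+:=(0,0,q),\qquad x_-:=x_++\frac{\pi\nu'+u}n,\qquad p=(q,u)\in\cP:=Q\times\{|u|\leq\varepsilon\},$$
where $\varepsilon\in(0,1)$ is fixed below. The orbits of $x_+$ and $x_-$ are free and distinct. We take
$$X_0:=\nu',\qquad X_j:=(\partial_{q_j},\partial_{q_j})\ \ (j=1,2),\qquad X_{2+j}:=(0,\partial_{u_j})\ \ (j=1,2,3),$$
where $(\partial_{u_j})=(\partial_{\theta_2},\partial_{q_1},\partial_{q_2})$. These give a basis of $\cN_p$.

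Write $s=(2\pi k+\tau)/n$ with $|\tau|\leq\pi$ and $-n/2<k\leq n/2$. Then
$$\zeta:=g_sx_+-x_-=\tau\nu_n+\frac{u^k}n,\qquad u^k:=(2k-1)\pi\nu'-u.$$
Both $|\zeta|$ and $\dist(g_sx_+,x_-)$ are comparable to $|\tau|+|2k-1|/n$. Hence
\begin{equation}\label{eq:sums}
\int_0^{2\pi}|\zeta|^{-2}ds=O(\log n)\qquad\text{and}\qquad\int_0^{2\pi}|\zeta|^{-3/2}ds=O(1).
\end{equation}

\smallskip
\emph{The harmonic form.} Let $(\Sigma_i)$ be a basis of $H_2(M;\Z)$ made of integral combinations of the spheres over the edges. Together with the two linking spheres, they generate $H_2(M^\circ;\Z)$. Choose integers $l_i\equiv\la w,\Sigma_i\ra\pmod2$ with
$$\Big|2\pi l_i-\frac t\pi\,n\log n\int_{\Sigma_i}\omega\Big|\leq2\pi,$$
and let $\kappa$ be the harmonic form for which the field \eqref{eq:f} satisfies $\int_{\Sigma_i}f=2\pi l_i$ for all $i$. This family is admissible for $w$. The loops have length $O(n)$ and stay away from the $\Sigma_i$, so $|d\alpha_\pm|=O(n)$ on the $\Sigma_i$. Therefore
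\begin{equation}\label{eq:kappa}
\kappa=\frac t\pi\,(n\log n)\,\omega+O(n).
\end{equation}

By \eqref{eq:f} and \eqref{eq:force}, the force is the sum of
\begin{align*}
\cF^1&:=d\alpha_+(X^-,\xi)|_{x_-}+d\alpha_-(X^+,\xi)|_{x_+},\\
\cF^2&:=(*d\alpha_+)(X^-,\xi)|_{x_-}-(*d\alpha_-)(X^+,\xi)|_{x_+},\\
\cF^3&:=\kappa^+(X^-,\xi)|_{x_-}-\kappa^-(X^+,\xi)|_{x_+}.
\end{align*}
We estimate these terms one at a time.

\smallskip
\emph{The first term.} The function
$$\Gamma(x,z):=4\pi^2\int_0^{2\pi}\big\la\nu_n(z),\mathsf G(z,g_sx)\nu_n(g_sx)\big\ra\,ds$$
is symmetric, and $\alpha_\s(\xi)=-\frac{n^2}\pi\Gamma(x_\s,\cdot)$. By invariance, $d\alpha_\s(X,\xi)=X(\alpha_\s(\xi))$. Setting $J(q,u):=\Gamma(x_+,x_-)$, we obtain
$$\cF^1(X_j)=-\frac{n^2}\pi\,\partial_{q_j}J,\qquad\cF^1(X_{2+j})=-\frac{n^3}\pi\,\partial_{u_j}J.$$
By \eqref{eq:green}, the integrand of $J$ equals
$$\frac{|\nu_n|^2}{|\zeta|^2}+\mathsf E(q,\zeta),\qquad|\partial_q\mathsf E|\leq C|\zeta|^{-3/2},\quad|\partial_\zeta\mathsf E|\leq C|\zeta|^{-2},$$
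where the norms are those of the metric at $q$. Note that $\zeta$ is independent of $q$ and that $\partial_u\zeta=O(1/n)$. By \eqref{eq:sums}, $\mathsf E$ contributes $O(1)$ to $\partial_qJ$ and $O(n^{-1}\log n)$ to $\partial_uJ$.

In the main term we extend each integral over $\tau$ to $\R$. This changes $\partial_qJ$ by $O(1)$ and $\partial_uJ$ by $O(1/n)$. Let $|\cdot|_n$ and $|\cdot|_*$ denote the distances to the lines $\R\nu_n$ and $\R\nu$ in the metric at $q$. The main term becomes
\begin{equation}\label{eq:mainterm}
\sum_{-n/2<k\leq n/2}\frac1n\int_\R\frac{|\nu_n|^2\,d\tau}{|\tau\nu_n+u^k/n|^2}=\sum_{-n/2<k\leq n/2}\frac{\pi|\nu_n|}{|u^k|_n}.
\end{equation}
We have $|\nu|/|\nu'|_*=K$. So the $q$-derivative of the $k$-th summand is
$$\frac{\partial_qK+O(1/n)}{|2k-1|}+O(|2k-1|^{-2}),$$
and $\sum_k|2k-1|^{-1}=\log n+O(1)$. The $u$-derivative of \eqref{eq:mainterm} converges uniformly to that of
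$$S(q,u):=\pi|\nu|\sum_{k\in\Z}\Big(\frac1{|u^k|_*}-\frac1{|(2k-1)\pi\nu'|_*}\Big).$$
Thus
\begin{equation}\label{eq:first}
\partial_qJ=(\log n)\,\partial_qK+O(1)\qquad\text{and}\qquad\partial_uJ=\partial_uS+o(1).
\end{equation}

\smallskip
\emph{The second term.} For a coordinate vector field $X$ set
$$\mathsf M(z,z'):=4\pi^2\big(*d_z[\mathsf G(z,z')\nu_n(z')]\big)(X,\nu_n).$$
Then $(*d\alpha_\s)(X,\xi)|_z=-\frac{n^2}\pi\int_0^{2\pi}\mathsf M(z,g_sx_\s)\,ds$. By \eqref{eq:green},
$$\mathsf M=\frac{S_1}D+\frac{S_2}{D^2}+O(\dist^{-3/2}),\qquad S_2:=-\big(*(d_zD\wedge\Pi\nu_n^\flat)\big)(X,\nu_n),$$
where $S_1$ and $S_2$ are smooth, uniformly in $n$.

For every one-form $\beta$ we have $(*(\beta\wedge\nu_n^\flat))(X,\nu_n)=0$. Both $d_zD$ and $\Pi\nu_n^\flat(z')-\nu_n^\flat(z)$ vanish on the diagonal, so $S_2$ vanishes there to second order. Exchanging $z$ and $z'$ therefore changes $S_1$ by $O(\dist)$ and $S_2$ by $O(\dist^3)$. It follows that
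$$\mathsf M(z,z')=O(\dist^{-2})\qquad\text{and}\qquad\mathsf M(z,z')-\mathsf M(z',z)=O(\dist^{-3/2}).$$
By invariance, $\int\mathsf M(x_+,g_sx_-)\,ds=\int\mathsf M(g_sx_+,x_-)\,ds$. So \eqref{eq:sums} gives
\begin{equation}\label{eq:second}
\cF^2(X_j)=O(n^2)\ \ (j=1,2),\qquad\cF^2(X_{2+j})=O(n^2\log n)\ \ (j=1,2,3).
\end{equation}

\smallskip
\emph{The third term.} Since $\omega$ is self-dual and $\omega(X,\nu)=X(\psi)$, estimate \eqref{eq:kappa} gives
\begin{equation}\label{eq:third}
\cF^3(X_j)=\frac t\pi(n^2\log n)\,\partial_{q_j}\psi+O(n^2),\qquad\cF^3(X_{2+j})=O(n^2\log n).
\end{equation}

\smallskip
\emph{The degree.} From \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:third} we conclude that, uniformly on $\cP$,
$$-\frac{\pi\,\cF_p(X_j)}{n^2\log n}\to\partial_{q_j}(K-t\psi),\qquad-\frac{\pi\,\cF_p(X_{2+j})}{n^3}\to\partial_{u_j}S\qquad\text{as \ }n\to\infty.$$
The function $S$ is even in $u$. Its Hessian at $u=0$ is a positive multiple of the nondegenerate form $3\la u,\nu'\ra_*^2-|\nu'|_*^2|u|_*^2$. We fix $\varepsilon$ so small that $\nabla_uS(q,\cdot)$ vanishes only at the origin of $\{|u|\leq\varepsilon\}$, for every $q\in Q$. Its degree on this ball is $\pm1$.

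By Lemma \ref{lem:rectangle}, the limit map $(\nabla_q(K-t\psi),\nabla_uS)$ has no zero on $\partial\cP$. Contracting $q$ to a point in the second component deforms it into a product map, so its degree is $\pm1$. The hypotheses of Theorem \ref{thm:principle} therefore hold for any fixed large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Every $SO(3)$-bundle over $M$ carries a Yang--Mills connection. If $b_2(M)>0$, this follows from Theorem \ref{thm:main1}. If $b_2(M)=0$, the bundle lifts to $SU(2)$, and we apply the theorem of Taubes \cite{t1} for a suitable orientation. It states that, in the absence of anti-self-dual harmonic two-forms, every $SU(2)$-bundle with $c_2\leq0$ has a self-dual connection.

Let $P$ be a principal $G$-bundle. As $M$ is simply connected, we may assume that $G$ is connected. Let $T$ be a maximal torus. The complement of a ball in $M$ is homotopy equivalent to a wedge of two-spheres, and $\pi_1(T)\to\pi_1(G)$ is onto. So there is a $T$-bundle over $M$ whose extension to $G$ agrees with $P$ outside the ball. The bundle $P$ is obtained from this extension by regluing the ball with an element of $\pi_3(G)$.

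Choose a long root in each of the $l$ simple ideals of the Lie algebra of $G$. Let $H$ be the subgroup generated by $T$ and the corresponding three-dimensional subgroups. These subgroups generate $\pi_3(G)$; see \cite[Section 8]{ahs}. Hence $P$ reduces to an $H$-bundle.

The group $H$ is a finite cover of $T'\times SO(3)^l$ for some torus $T'$. A connection on the $H$-bundle is thus the same as a connection on a $T'$-bundle together with connections on $l$ bundles with group $SO(3)$. We take the first one with harmonic curvature and the others Yang--Mills. The induced connection on $P$ solves \eqref{eq:YM}. If $b_2(M)>0$ and $l\geq1$, Theorem \ref{thm:main1} lets us make its energy as large as we wish.
\end{proof}

\end{document}
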